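\documentclass{amsart}
\usepackage{mathptmx}
\usepackage{amscd,amssymb,enumerate,bm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{theorem}

\def\Ass{\operatorname{Ass}}
\def\coker{\operatorname{coker}}
\def\Ext{\operatorname{Ext}}
\def\Hom{\operatorname{Hom}}
\def\image{\operatorname{image}}
\def\RHom{\operatorname{RHom}}
\def\RG{\mathrm{R}\Gamma}
\def\Spec{\operatorname{Spec}}
\def\Tor{\operatorname{Tor}}
\def\Ltensor{\otimes^{\mathrm{L}}}

\def\bsf{{\boldsymbol{f}}}
\def\bsu{{\boldsymbol{u}}}
\def\bsx{{\boldsymbol{x}}}
\def\bsz{{\boldsymbol{z}}}

\def\fraka{\mathfrak{a}}
\def\frakb{\mathfrak{b}}
\def\frakc{\mathfrak{c}}
\def\frakm{\mathfrak{m}}
\def\frakp{\mathfrak{p}}
\def\frakq{\mathfrak{q}}

\def\AA{\mathbb{A}}
\def\FF{\mathbb{F}}
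\def\QQ{\mathbb{Q}}
\def\ZZ{\mathbb{Z}}

\def\calD{\mathcal{D}}
\def\calH{\mathcal{H}}
\def\calO{\mathcal{O}}

\def\hat{\widehat}
\def\to{\longrightarrow}

\begin{document}
\title[Local cohomology in large residue characteristic]{Local cohomology modules of a regular ring have finitely many associated primes in large residue characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $R$ be a regular ring, and $\fraka$ an ideal such that $R/\fraka$ is defined over a Dedekind domain by $n$ polynomials of degree at most $n$ in $n$ variables. We prove that after inverting an integer that depends only on $n$, each local cohomology module $H^k_\fraka(R)$ has finitely many associated primes, finite Bass numbers, and injective dimension at most the dimension of its support. The ring $R$ may be arbitrarily ramified. Thus Lyubeznik's conjecture, recently disproved by Ma, can fail only at primes that are small in terms of $n$. The same conclusions hold for every ideal of every regular ring, after inverting an integer that depends on the ideal.
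\end{abstract}
\maketitle

\section{Introduction}

Huneke~\cite[Problem~4]{Huneke} asked whether the set of associated primes of a local cohomology module $H^k_\fraka(R)$ of a Noetherian ring is always finite. Singh~\cite{Singh}, Katzman~\cite{Katzman}, and Singh and Swanson~\cite{SS} found singular rings for which it is not.

For regular rings, finiteness was proved by Huneke and Sharp~\cite{HS} in prime characteristic, and by Lyubeznik for local and affine rings containing $\QQ$~\cite{Ly1} and for unramified local rings of mixed characteristic~\cite{Ly3}. Bhatt, Blickle, Lyubeznik, Singh, and Zhang~\cite{BBLSZ} proved it for smooth $\ZZ$-algebras, and Murayama~\cite{Murayama} for excellent locally unramified regular rings of finite dimension. These are cases of the following, from~\cite[Remark~3.7]{Ly1}:

\begin{conjecture}[Lyubeznik]
For every ideal $\fraka$ of a regular ring $R$, and every integer $k$, the set $\Ass H^k_\fraka(R)$ is finite.
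\end{conjecture}

Ma~\cite{Ma} recently disproved the conjecture, and showed that Bass numbers can be infinite as well. The examples are regular local rings $(R,\frakm)$ that are \emph{ramified}, i.e., the residue characteristic $p$ is a nonzero element of $\frakm^2$. They are built from a simplicial complex with $p$-torsion in its homology, so the number of variables and equations needed to define $R/\fraka$ grows with $p$. We show that some growth of this kind is forced in any counterexample. Once $p$ is large in terms of the equations of $R/\fraka$, the conjecture is true, however $R$ ramifies:

\begin{theorem}
\label{theorem:main}
For each positive integer $n$ there is a positive integer $N$ with the following property. Let $R$ be a regular ring in which $N$ is invertible, and $\fraka$ an ideal such that $R/\fraka$ is isomorphic to
\[
V[x_1,\dots,x_n]/(f_1,\dots,f_n)\qquad\text{or}\qquad V[[x_1,\dots,x_n]]/(f_1,\dots,f_n)\,,
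\]
where $V$ is a Dedekind domain or a field, and the $f_i$ are polynomials of degree at most $n$. Then, for each $k$:
\begin{enumerate}[\quad\rm(1)]
\item The set $\Ass H^k_\fraka(R)$ is finite.
\item The Bass numbers of $H^k_\fraka(R)$ are finite.
\item The injective dimension of $H^k_\fraka(R)$ is at most the dimension of its support.
\end{enumerate}
\end{theorem}

The integer $N$ is independent of $R$, of $V$, and of the coefficients of the $f_i$. This is the content of the theorem. A finitely generated regular $\ZZ$-algebra is smooth away from finitely many primes, and there \cite{BBLSZ} gives~(1). The remaining primes vary with the coefficients and can be arbitrarily large; Theorem~\ref{theorem:main} covers all of them except the divisors of $N$. Assertion~(3) holds for regular rings containing a field~\cite{HS,Ly1}, but at small primes it fails even for unramified rings~\cite{DSZ,HNPW}. We do not estimate $N$.

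If $N$ is allowed to depend on the ideal, then no hypothesis on $R/\fraka$ is needed:

\begin{theorem}
\label{theorem:all}
Let $\fraka$ be an ideal of a regular ring $R$. Then the modules $H^k_\fraka(R)$ have $p$-torsion for only finitely many primes $p$, and there is a positive integer $N$ such that the modules $H^k_\fraka(R[1/N])$ satisfy {\rm(1)}, {\rm(2)}, and {\rm(3)} above.
\end{theorem}

For smooth $\ZZ$-algebras, the assertion about $p$-torsion is the key result of~\cite{BBLSZ}, and it is an input to our proofs. To prove Theorem~\ref{theorem:main}, we treat the coefficients of the $f_i$ as variables. By flattening and resolution of singularities, finitely many smooth $\ZZ$-algebras account for all choices of coefficients, and a Frobenius argument shows that their local cohomology commutes with specializing the coefficients. The equation that makes $R$ ramified can then be exchanged for one of the equations that define the specialization.

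The tools are collected in \S\ref{section:tools}, the main theorem is proved in \S\ref{section:main}, and Theorem~\ref{theorem:all} in \S\ref{section:all}. Statements for large residue characteristic and bounded degree are in the tradition of the Ax--Kochen--Ershov principle; Schoutens~\cite{Schoutens} proved several of the homological conjectures in that form.

\section{Bass numbers, $\calD$-modules, and Frobenius}
\label{section:tools}

\subsection{Bass numbers}
\label{subsection:bass}

Let $R$ be a regular ring, and $\frakq$ a prime ideal of height $d$. We write $\kappa(\frakq)$ for the residue field, $E(\frakq)$ for its injective hull, and $\mu^j(\frakq,H)$ for the Bass numbers of a module $H$. For a bounded complex $X$ of $R$-modules, the Koszul and \v Cech complexes on a regular system of parameters give
\begin{equation}
\label{equation:duality}
\RHom_{R_\frakq}(\kappa(\frakq),X_\frakq)\ \cong\ \kappa(\frakq)\Ltensor_RX[-d]\,,
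\qquad
\RG_\frakq(X_\frakq)\ \cong\ E(\frakq)\Ltensor_RX[-d]\,.
\end{equation}
In particular, $\mu^j(\frakq,H)$ is the dimension of $\Tor^R_{d-j}(H,\kappa(\frakq))$.

Call $H$ \emph{tame at $\frakq$} if each $H^j_\frakq(H_\frakq)$ is a finite direct sum of copies of $E(\frakq)$. The number of copies is then $\mu^j(\frakq,H)$, by~\cite[Lemma~1.4]{Ly1}. Suppose $H$ is tame at every prime. Then its Bass numbers are finite and, by Grothendieck's vanishing theorem, its injective dimension is at most the dimension of its support. By~\cite[Theorem~3.4]{Ly1}, the modules $H^k_\fraka(R)$ are tame at all primes of residue characteristic zero.

\subsection{Holonomic $\calD$-modules}
\label{subsection:D}

Let $A$ be a smooth $\QQ$-algebra. A \emph{holonomic complex} over $A$ is a bounded complex of $\calD(A)$-modules with holonomic cohomology. We use the following facts, for which see~\cite[\S\S1.6, 1.7, 3.1, 3.2]{HTT}.

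Holonomic complexes are preserved by cones and truncations, by $\RG_\frakb$ for an ideal $\frakb$, and by $A'\Ltensor_A-$ for a homomorphism $A\to A'$ of smooth $\QQ$-algebras. A holonomic module is locally free of finite rank on a dense open set. Hence, given a holonomic complex $K$, one can partition $\Spec A$ into finitely many smooth locally closed subschemes $\Sigma$ such that the cohomology of $\calO_\Sigma\Ltensor_AK$ is locally free. If such a $\Sigma$ is closed, then by Kashiwara's theorem each cohomology module of $\RG_\Sigma(K)$ has an exhaustive increasing filtration whose quotients are projective $\calO_\Sigma$-modules.

Popescu's theorem~\cite{Popescu} says that a regular ring containing $\QQ$ is a filtered colimit of smooth $\QQ$-algebras. Murayama~\cite{Murayama} combined it with perverse sheaves to prove the next lemma for excellent rings of finite dimension. We need the lemma without those hypotheses.

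\begin{lemma}
\label{lemma:rational}
If $R$ is a regular ring containing $\QQ$, then each set $\Ass H^k_\fraka(R)$ is finite.
\end{lemma}

\begin{proof}
Let $A\to R$ be a homomorphism with $A$ smooth over $\QQ$, let $K$ be a holonomic complex over $A$, and set $X=R\Ltensor_AK$. We show that $\Ass H^0(X)$ is finite. This suffices: take for $A$ a polynomial ring whose variables map to generators of $\fraka$, and for $K$ a shift of the \v Cech complex on the variables.

The sets
\[
Z_b\ =\ \big\{\frakq\in\Spec R\ \mid\ H^{-b}(\kappa(\frakq)\Ltensor_RX)\neq0\big\}
\]
are constructible, so each has finitely many minimal elements; all but finitely many are empty. Let $Y(K)$ be the support of $\tau^{<0}X$. If $X_\frakq$ has no cohomology below degree $i$, then $\frakq$ is associated to $H^i(X)$ precisely when $\Ext^i_{R_\frakq}(\kappa(\frakq),X_\frakq)\neq0$. By~\eqref{equation:duality}, it follows that $Y(K)$ is the union of the sets $V(\frakq)$, where $\frakq$ is minimal in some $Z_b$ and has height less than $b$. Thus $Y(K)$ is closed. If it is empty, then each associated prime of $H^0(X)$ lies in $Z_b$ for $b$ equal to its height, and is therefore minimal in $Z_b$; so we are done in that case. We proceed by Noetherian induction on $Y(K)$, allowing $A$ to vary.

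Let $\frakq$ be minimal in $Y(K)$, of height $h$. Its contraction to $A$ lies in a smooth subscheme $\Spec(A/\frakc)_c$ on which the derived restriction of $K$ has locally free cohomology. Choose generators $y_1,\dots,y_m$ of $\frakq$ that include the images of generators of $\frakc$, such that $y_1,\dots,y_h$ generate $\frakq R_\frakq$. Choose a multiple $s\notin\frakq$ of $c$ with $s\frakq\subseteq(y_1,\dots,y_h)$. By Popescu's theorem, $A\to R$ factors through a smooth $\QQ$-algebra to which these elements and relations lift. Replace $A$ by this algebra and $K$ by its pullback, and set $\frakb=(y_1,\dots,y_m)A$.

The elements $y_1,\dots,y_h$ are part of a regular system of parameters of $A_{\frakq\cap A}$, since this is true of their images in $R_\frakq$. After replacing $s$ by a multiple outside $\frakq$, the scheme $\Sigma=\Spec(A/\frakb)_s$ is thus smooth of codimension $h$. By construction, $\calO_\Sigma\Ltensor_AK$ has locally free cohomology. Also $\Tor^A_i(\calO_\Sigma,R_\frakq)=0$ for $i>0$, so Kashiwara's theorem gives the same vanishing for the cohomology modules of $\RG_\frakb(K)$. Setting $L=\tau^{<0}\RG_\frakb(K)$, we obtain
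\[
R_\frakq\Ltensor_AL\ \cong\ \tau^{<0}\RG_\frakq(X_\frakq)\ \cong\ \tau^{<0}X_\frakq\,,
\]
where the second isomorphism holds because $\tau^{<0}X_\frakq$ is supported at the closed point.

Let $K'$ be the cone of $L\to K$. Then $\frakq\notin Y(K')$, and $R\Ltensor_AK'$ agrees with $X$ outside $V(\frakq)$. Hence $Y(K')\subsetneq Y(K)$. Since $R\Ltensor_AL$ has cohomology only in negative degrees, we have $H^0(R\Ltensor_AK')=H^0(X)$, and the induction is complete.
\end{proof}

\subsection{Koszul and local cohomology over $\ZZ$}
\label{subsection:models}

Let $A$ be a smooth $\ZZ$-algebra, and $\bsf$ a finite sequence in $A$. Denote the Koszul and local cohomology modules by
\[
M^k\ =\ H^k(\bsf;A)\qquad\text{and}\qquad\calH^k\ =\ H^k_{(\bsf)}(A)\,.
\]
We call the pair $(A,\bsf)$ a \emph{model} if:
\begin{enumerate}[\quad\rm(a)]
\item each $M^k$ is torsion-free over $\ZZ$; and
\item $\Spec A$ has a finite partition into affine locally closed subschemes $\Sigma$, smooth over $\ZZ$, such that $V(\bsf)$ is a union of strata and each $\Tor^A_i(M^k,\calO_\Sigma)$ is locally free over $\calO_\Sigma$.
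\end{enumerate}
Every pair becomes a model after inverting an integer. Indeed, the $M^k$ are finitely generated and have finite projective dimension. Noetherian induction gives a finite partition into integral subschemes that satisfies~(b), apart from the smoothness of the strata of positive characteristic. Inverting an integer removes those strata and the torsion in the $M^k$.

For the rest of this section, let $(A,\bsf)$ be a model and $p$ a prime. By~\cite[Theorem~3.1~(1)]{BBLSZ}, a prime that is a nonzerodivisor on $M^k$ is one on $\calH^k$. So all the $\calH^k$ are torsion-free, and
\[
M^k/pM^k\ =\ H^k(\bsf;A/pA)\,,\qquad\calH^k/p\calH^k\ =\ H^k_{(\bsf)}(A/pA)\,.
\]
Let $F$ denote base change along the Frobenius map of a ring of characteristic $p$; it is exact if the ring is regular. By~\cite[Proposition~1.11~(b)]{Ly2}, the natural map $M^k\to\calH^k$ identifies $\calH^k/p\calH^k$ with the direct limit of a system
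\begin{equation}
\label{equation:limit}
\CD
M^k/pM^k@>\beta>>F(M^k/pM^k)@>F(\beta)>>F^2(M^k/pM^k)@>>>\cdots\,.
\endCD
\end{equation}
Since $M^k$ and $\calH^k$ are torsion-free, their Tor modules with an $A/pA$-module may be computed after reduction modulo $p$.

\begin{lemma}
\label{lemma:frobenius}
Let $Q$ be a Noetherian $A/pA$-algebra, and $r\ge0$. If $\Tor^A_i(M^k,Q)=0$ for all $i>r$, then $\Tor^A_i(\calH^k,Q)=0$ for all $i>r$.
\end{lemma}

\begin{proof}
Let $P_\bullet$ be a finite resolution of $M^k/pM^k$ by finitely generated projective $A/pA$-modules. The hypothesis says that $P_{\ge r}\otimes Q$ is acyclic. Over any Noetherian ring of characteristic $p$, the functor $F$ preserves the acyclicity of finite complexes of finitely generated projective modules, by Peskine and Szpiro~\cite[Th\'eor\`eme~I.1.7]{PS}. Hence $F^e(P_{\ge r})\otimes Q=F^e(P_{\ge r}\otimes Q)$ is acyclic for each $e$. As $F^e(P_\bullet)$ resolves $F^e(M^k/pM^k)$, the result follows from~\eqref{equation:limit}.
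\end{proof}

Let $A\to\kappa$ be a homomorphism to a field of characteristic $p$. Let $C$ be a Cohen ring of $\kappa$, i.e., a complete discrete valuation ring with $C/pC=\kappa$. The point $\Spec\kappa$ maps to a stratum $\Sigma$, and smoothness gives a lift $\Spec C\to\Sigma$. We call the resulting map $A\to C$ an \emph{adapted lift}. If $\bsf$ maps to zero in $\kappa$, then it maps to zero in $C$.

The dimension count in the next proof is that of Huneke and Sharp~\cite{HS}. The last step is the standard fact that local cohomology is a crystal.

\begin{lemma}
\label{lemma:crystal}
Let $(T,\frakm,\kappa)$ be a complete Noetherian local $A$-algebra with $\kappa$ of characteristic $p$, and let $E$ be an $\frakm$-torsion $T$-module. Then $\Tor^A_i(\calH^k,E)\cong E^t$, where
\[
t\ =\ \dim_\kappa\Tor^A_i(\calH^k,\kappa)\ \le\ \dim_\kappa\Tor^A_i(M^k,\kappa)\,.
\]
\end{lemma}

\begin{proof}
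Set $W=\Tor^A_i(M^k,\kappa)$. By~\eqref{equation:limit}, the space $\Tor^A_i(\calH^k,\kappa)$ is the direct limit of the spaces $F^e(W)$, along the Frobenius pullbacks of one map $W\to F(W)$. The images of the $F^e(W)$ in the limit form an ascending chain, and all have the same dimension. Hence the map $W\to\Tor^A_i(\calH^k,\kappa)$ is surjective, which gives the inequality.

Let $A\to C$ be an adapted lift. By~(b), the map $\Tor^A_i(M^k,C)\to W$ is surjective. Therefore $L_i=\Tor^A_i(\calH^k,C)$ surjects onto $\Tor^A_i(\calH^k,\kappa)$. This holds for all $i$, so each $L_i$ is a flat $C$-module, and $L_i/pL_i=\Tor^A_i(\calH^k,\kappa)$. Lifting a basis gives a map $C^t\to L_i$ that is an isomorphism modulo each power of $p$.

Choose a homomorphism $C\to T$ that induces the identity on $\kappa$. The composition $A\to C\to T$ is a second $A$-algebra structure on $T$, and for this structure
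\[
\Tor^A_i(\calH^k,E)\ \cong\ L_i\otimes_CE\ \cong\ E^t\,.
\]

It remains to see that the two structures give isomorphic Tor modules. Let $\Delta$ be the kernel of $A\otimes_\ZZ A\to A$, and set $P^m=(A\otimes_\ZZ A)/\Delta^{m+1}$. The two structures agree modulo $\frakm$, so $E_m=(0:_E\frakm^{m+1})$ is a $P^m$-module. Since $A$ is smooth, both maps $A\to P^m$ are flat. The two extensions of the ideal $(\bsf)$ define the same closed subset $Z$ of $\Spec P^m$. For either structure, flat base change therefore gives
\[
\Tor^A_i(\calH^k,E_m)\ \cong\ \Tor^{P^m}_i\big(H^k_Z(P^m),E_m\big)\,,
\]
compatibly in $m$. Now pass to the direct limit.
\end{proof}

\section{The main theorem}
\label{section:main}

Write $\bsx=x_1,\dots,x_n$. In view of \S\ref{subsection:bass}, Theorem~\ref{theorem:main} follows from the cases $S=V[\bsx]$ and $S=V[[\bsx]]$ of the next result.

\begin{theorem}
\label{theorem:precise}
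For each $n$ there is a positive integer $N$ with the following property. Let $V$ be a Dedekind domain or a field, let $\bsf=f_1,\dots,f_n$ be elements of $V[\bsx]$ of degree at most $n$, and let $S$ be a regular ring that is flat over $V[\bsx]$. Let $R$ be a regular ring in which $N$ is invertible, and $\fraka$ an ideal with $R/\fraka\cong S/\bsf S$. Then, for all $j$ and $k$:
\begin{enumerate}[\quad\rm(1)]
\item The module $H^k_\fraka(R)$ is tame at every prime.

\item Let $\frakq\supseteq\fraka$ be a prime of positive residue characteristic, $\frakq'$ the corresponding prime of $S$, and $c=\dim S_{\frakq'}-\dim R_\frakq$. Then
\[
\mu^j\big(\frakq,H^k_\fraka(R)\big)\ =\ \mu^j\big(\frakq',H^{k+c}_{(\bsf)}(S)\big)\ \le\ \mu^j\big(\frakq',H^{k+c}(\bsf;S)\big)\,.
\]

\item The set $\Ass H^k_\fraka(R)$ is finite.
\end{enumerate}
\end{theorem}

The integer $N$ is supplied by the following lemma.

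\begin{lemma}
\label{lemma:family}
For each $n$ there is a positive integer $N$ with the following property. Let $V$ be a discrete valuation ring or a field, of residue characteristic $p>0$ not dividing $N$. Then every sequence of $n$ elements of $V[\bsx]$ of degree at most $n$ is the image of $\bsf$ under a homomorphism $A\to V[\bsx]$, where $(A,\bsf)$ is a model and
\[
\Tor^A_i(M^k,V[\bsx])\ =\ 0\ =\ \Tor^A_i(\calH^k,V[\bsx])\qquad\text{for all $k$ and all $i>0$}\,.
\]
\end{lemma}

\begin{proof}
The coefficients of such a sequence define a map from $\Spec V$ to an affine space over $\ZZ$ whose dimension depends only on $n$. We show that for each closed subset $Y$ of this space, there is an integer that works for all sequences for which $\Spec V$ maps into $Y$. By Noetherian induction, assume this for the proper closed subsets of $Y$. We may take $Y$ to be an integral scheme. If it has characteristic $\ell>0$, then the integer $\ell$ works vacuously, so assume it has characteristic zero.

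Consider the Koszul complex of the universal sequence on $\AA^n_Y$, with differentials $d^k$. For a birational morphism $Y'\to Y$ with $Y'$ integral, the image of the pullback of $d^k$ is the pullback of $\image(d^k)$ modulo its $\calO_{Y'}$-torsion. By the flattening theorem of Raynaud and Gruson~\cite[Th\'eor\`eme~I.5.2.2]{RG}, there is a proper birational $Y'\to Y$ for which all these images are flat over $Y'$. This persists under further birational base change. By Hironaka's resolution of singularities~\cite{Hironaka} applied to $Y'_\QQ$, we may therefore invert an integer and assume that $Y'$ is also smooth over $\ZZ$.

Cover $Y'$ by finitely many affine open sets $\Spec B$. After inverting another integer, each ring $A=B[\bsx]$, with the universal sequence, is a model. The coboundaries in its Koszul complex are $B$-flat, and hence so are the cocycles. Thus each $M^k$ has a $B$-flat resolution of length one.

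There is a dense open subset $U$ of $Y$ over which $Y'\to Y$ is an isomorphism, and over which the modules $M^k$ and $\calH^k\otimes\QQ$ are flat. For $M^k$, this is generic freeness. The module $\calH^k\otimes\QQ$ is holonomic, so it has a good filtration. The associated graded module is finitely generated over a finitely generated commutative $(B\otimes\QQ)$-algebra, and generic freeness applies to it; compare~\cite{CS}.

Take the product of the integers inverted so far and an integer that works for $Y\smallsetminus U$. We need only treat sequences for which the generic point of $\Spec V$ maps to $U$. By the valuative criterion of properness, the map then lifts to $Y'$. As $V$ is local, the lift is given by a homomorphism $B\to V$ for one of the rings $B$. Set $A=B[\bsx]$, so that
\[
\Tor^A_i(-,V[\bsx])\ =\ \Tor^B_i(-,V)\,.
\]

The flat resolution shows that $\Tor^B_i(M^k,V)$ is zero for $i>1$, and is a torsion-free $V$-module for $i=1$. By the choice of $U$, the latter is also a torsion module, so it is zero.

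We turn to $\calH^k$. If $p=0$ in $V$, apply Lemma~\ref{lemma:frobenius} with $Q=V[\bsx]$ and $r=0$. Otherwise, apply it with $Q=(V/pV)[\bsx]$ and $r=1$. This gives $\Tor^B_i(\calH^k,V/pV)=0$ for $i>1$, so $p$ is a nonzerodivisor on $\Tor^B_i(\calH^k,V)$ for $i>0$. These modules vanish after inverting $p$, by the choice of $U$, and hence they are zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:precise}]
Take $N$ as in Lemma~\ref{lemma:family}. By \S\ref{subsection:bass}, it suffices for (1) and (2) to consider a prime $\frakq\supseteq\fraka$ of residue characteristic $p>0$. Replace $R$ and $S$ by the completions of $R_\frakq$ and $S_{\frakq'}$, and localize $V$ at the contraction of $\frakq'$. Let $\kappa$ be the common residue field of $R$ and $S$, and set $d=\dim S$. Since $S$ is flat over $V[\bsx]$, the lemma provides a model $(A,\bsf)$ and a map $A\to S$, taking $\bsf$ to the given sequence, such that
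\begin{equation}
\label{equation:independent}
\Tor^A_i(M^k,S)\ =\ 0\ =\ \Tor^A_i(\calH^k,S)\qquad\text{for all $k$ and all $i>0$}\,.
\end{equation}

\emph{Step 1: a common presentation.} Let $A\to C$ be an adapted lift of $A\to\kappa$; it sends $\bsf$ to zero. The fiber product
\[
\big(R\times_{R/\fraka}S\big)\times_\kappa C
\]
is a complete Noetherian local ring with residue field $\kappa$. It is therefore a quotient of a formal power series ring $(T,\frakm)$ over $C$. The induced maps $T\to R$ and $T\to S\times_\kappa C$ are surjective. Since $A$ is smooth over $\ZZ$ and $T$ is complete, the map $A\to S\times_\kappa C$ lifts to $A\to T$. We then have a local homomorphism $T\to C$ that kills $\bsf$. As $p\notin p^2C$, it follows that
\begin{equation}
\label{equation:unramified}
p\ \notin\ \bsf T+\frakm^2\,.
\end{equation}

The kernel of $T\to S$ is generated by a regular sequence $\bsu=u_1,\dots,u_a$. The kernel of $T\to R$ is generated by part of a regular system of parameters, of length $b=a+c$. The preimage of $\fraka$ in $T$ is $J=(\bsf,\bsu)T$.

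The module $H^a_{(\bsu)}(T)$ has an exhaustive increasing filtration whose quotients are free $S$-modules. By~\eqref{equation:independent}, its higher Tor modules with each $\calH^k$ vanish. Hence
\begin{equation}
\label{equation:formula}
H^{k+a}_J(T)\ \cong\ \calH^k\Ltensor_AH^a_{(\bsu)}(T)\ \cong\ H^a_{(\bsu)}\big(\calH^k\otimes_AT\big)\,.
\end{equation}
Let $E$ be the injective hull of $\kappa$ over $T$. Since $\RG_\frakm\big(H^a_{(\bsu)}(T)\big)\cong E[-d]$, Lemma~\ref{lemma:crystal} gives
\begin{equation}
\label{equation:tame}
H^j_\frakm\big(H^{k+a}_J(T)\big)\ \cong\ \Tor^A_{d-j}(\calH^k,E)\ \cong\ E^{t(j,k)}\,,
\end{equation}
where $t(j,k)=\dim_\kappa\Tor^A_{d-j}(\calH^k,\kappa)$.

\emph{Step 2: if $g\in J$ and $g\equiv p\bmod\frakm^2$, then $g$ acts surjectively on each $H^k_J(T)$.} Write
\[
g\ \equiv\ r_1u_1+\dots+r_au_a\ \bmod\bsf T\,.
\]
By~\eqref{equation:unramified}, some $r_i$ is a unit, say $r_1$. Then $J=(\bsf,g,u_2,\dots,u_a)T$. Each element of $\calH^k\otimes_AT$ is killed by a power of $(\bsf)$, so~\eqref{equation:formula} yields
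\[
H^{k+a}_J(T)\ \cong\ H^a_J\big(\calH^k\otimes_AT\big)\ \cong\ H^a_{(g,u_2,\dots,u_a)}\big(\calH^k\otimes_AT\big)\,.
\]
The last module is a quotient of the localization of $\calH^k\otimes_AT$ at $gu_2\cdots u_a$. Thus $g$ acts surjectively on it.

\emph{Step 3: for each $k$, we have}
\begin{equation}
\label{equation:kashiwara}
H^k_\fraka(R)\ \cong\ \RHom_T\big(R,H^{k+b}_J(T)\big)\,.
\end{equation}
Suppose $T=T_0[[\bsz]]$, where the variables $\bsz=z_1,\dots,z_m$ lie in $J$, and set $J_0=J\cap T_0$. The module $H^m_{(\bsz)}(T)$ is free over $T_0$ on the inverse monomials, and
\begin{equation}
\label{equation:variables}
H^{k+m}_J(T)\ \cong\ H^k_{J_0}(T_0)\otimes_{T_0}H^m_{(\bsz)}(T)\,.
\end{equation}
Computing with the Koszul complex on $\bsz$, we get $\RHom_T\big(T_0,H^{k+m}_J(T)\big)\cong H^k_{J_0}(T_0)$.

Consider the image of $\ker(T\to R)$ in $\frakm/\frakm^2$. If it does not contain the class of $p$, then generators of the kernel can be taken as $b$ of the variables of $T$ over $C$. In this case $T_0\cong R$, and~\eqref{equation:kashiwara} follows.

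Otherwise, the kernel has generators $z_1,\dots,z_{b-1},g$ with $g\equiv p\bmod\frakm^2$. The $z_i$ can be taken as variables, so $T=T_0[[\bsz]]$. Replacing $g$ by its constant term with respect to $\bsz$ preserves the congruence, and gives $R=T_0/gT_0$. By Step~2 and~\eqref{equation:variables}, the element $g$ acts surjectively on each $H^k_{J_0}(T_0)$. We thus have exact sequences
\[
\CD
0@>>>H^k_\fraka(R)@>>>H^{k+1}_{J_0}(T_0)@>g>>H^{k+1}_{J_0}(T_0)@>>>0\,.
\endCD
\]
These say that $H^k_\fraka(R)\cong\RHom_{T_0}\big(R,H^{k+1}_{J_0}(T_0)\big)$, and~\eqref{equation:kashiwara} follows by adjunction.

\emph{Step 4: conclusion.} The functor $\RHom_T(R,-)$ commutes with $\RG_\frakm$, and the modules in~\eqref{equation:tame} are injective. Therefore~\eqref{equation:kashiwara} gives
\[
H^j_\frakq\big(H^k_\fraka(R)\big)\ \cong\ \Hom_T\big(R,E^{t(j,k+c)}\big)\ \cong\ E(\frakq)^{t(j,k+c)}\,.
\]
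This proves (1), and shows that $\mu^j(\frakq,H^k_\fraka(R))=t(j,k+c)$.

By~\eqref{equation:independent}, we have $\calH^k\Ltensor_AS\cong H^k_{(\bsf)}(S)$ and $M^k\Ltensor_AS\cong H^k(\bsf;S)$. Hence, by~\eqref{equation:duality} and Lemma~\ref{lemma:crystal},
\[
\mu^j\big(\frakq',H^k_{(\bsf)}(S)\big)\ =\ t(j,k)\ \le\ \dim_\kappa\Tor^A_{d-j}(M^k,\kappa)\ =\ \mu^j\big(\frakq',H^k(\bsf;S)\big)\,,
\]
which proves (2).

For (3), return to the original rings. By (2) with $j=0$, each associated prime of $H^k_\fraka(R)$ of positive residue characteristic corresponds to an associated prime of the finitely generated $S$-module $\bigoplus_iH^i(\bsf;S)$. The other associated primes correspond to those of $H^k_\fraka(R\otimes\QQ)$, and Lemma~\ref{lemma:rational} applies.
\end{proof}

The following examples show that the hypothesis on $N$ cannot be dropped.

\begin{example}
Let $I\subset\ZZ[x_1,\dots,x_6]$ be the Stanley--Reisner ideal of the six-vertex triangulation of the real projective plane. For a prime $p$ and a power series $h\in(y_1,y_2)$, set
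\[
R\ =\ \ZZ_p[[x_1,\dots,x_6,y_1,\dots,y_6]]/(p+h)\qquad\text{and}\qquad\fraka\ =\ IR+(y_1,y_2)R\,.
\]
The ring $R$ is regular. For $p=2$, Ma~\cite{Ma} gives an $h$ for which $H^6_\fraka(R)$ has infinitely many associated primes. Since $R/\fraka$ is a power series ring over $\FF_p$ modulo a fixed monomial ideal, Theorem~\ref{theorem:main} shows that for all but finitely many $p$, no choice of $h$ has this effect. On the other hand, every prime occurs for a suitable simplicial complex~\cite[Remark~3~(b)]{Ma}. So each prime divides $N$ once $n$ is large enough.
\end{example}

\begin{example}
With $I$ as above, the module $H^4_I(\ZZ_2[[x_1,\dots,x_6]])$ is nonzero, is supported at the maximal ideal, and is annihilated by $2$; see~\cite[\S4]{DSZ}. It is therefore not injective, so Theorem~\ref{theorem:main}~(3) needs the hypothesis on $N$ even when $R$ is unramified.
\end{example}

\section{Arbitrary ideals of a regular ring}
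\label{section:all}

Models can also be obtained from Popescu's theorem. This gives the following result, which contains Theorem~\ref{theorem:all}. Note that a regular ring need not become unramified when an integer is inverted: for instance, a Dedekind domain can be ramified over infinitely many primes.

\begin{theorem}
\label{theorem:arbitrary}
Let $R$ be a regular ring, and $\fraka$ an ideal. There is a positive integer $N$ such that, for each $k$, the module $H^k_\fraka(R[1/N])$ is torsion-free over $\ZZ$, is tame at every prime, and has finitely many associated primes.
\end{theorem}

\begin{proof}
The ring $R$ is a finite product of domains. After inverting an integer, we may assume that it is flat over $\ZZ$. Fix generators $\bsf$ of $\fraka$, and set $R_\QQ=R\otimes\QQ$.

Extend each differential $d^k$ of the Koszul complex $K^\bullet(\bsf;R_\QQ)$ to a finite resolution of its cokernel by finitely generated projective modules. By Popescu's theorem, there is a smooth $\QQ$-algebra $A_0$, mapping to $R_\QQ$, over which $\bsf$ and these complexes are defined. Let $P_\bullet$ be one of the complexes over $A_0$. We claim that it is acyclic at the contraction $\frakp$ of each prime $\frakq$ of $R_\QQ$.

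By~\cite[Theorem~1.1]{AFH}, there is a factorization $(A_0)_\frakp\to T\to\hat{R_\frakq}$ into local homomorphisms of Noetherian local rings, the first flat with regular closed fiber, and the second surjective. The ring $T$ is regular, so the kernel of the second map is generated by a regular sequence. Since $P_\bullet\otimes\hat{R_\frakq}$ is acyclic, so is $P_\bullet\otimes T$ by Nakayama's lemma. The claim follows by faithful flatness.

Thus the modules $\coker(d^k)$ over $A_0$ have no higher Tor with $R_\QQ$. The same is then true of the modules $\image(d^k)$, and of the Koszul cohomology modules. Spreading out, we obtain an integer $N$, a model $(A,\bsf)$ with $A\otimes\QQ=A_0$, and a map $A\to R[1/N]$ taking $\bsf$ to the given sequence. Replace $R$ by $R[1/N]$. The $R$-modules $\Tor^A_i(M^k,R)$ are finitely generated, and all but finitely many are zero. After inverting a further integer, they vanish for $i>0$ and are torsion-free over $\ZZ$ for $i=0$.

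Let $p$ be a prime. We now have $\Tor^A_i(M^k,R/pR)=0$ for $i>0$, so Lemma~\ref{lemma:frobenius} gives
\begin{equation}
\label{equation:modp}
\Tor^A_i(\calH^k,R/pR)\ =\ 0\qquad\text{for all $k$ and all $i>0$}\,.
\end{equation}
As the \v Cech complex is a bounded complex of flat modules, the composition
\[
\calH^k\otimes_AR/pR\ \to\ H^k_\fraka(R)/pH^k_\fraka(R)\ \to\ H^k_\fraka(R/pR)
\]
is an isomorphism. The second map is always injective, so both maps are isomorphisms. The long exact sequence for multiplication by $p$ now shows that $p$ is a nonzerodivisor on each $H^k_\fraka(R)$. This holds for all $p$. The associated primes of $H^k_\fraka(R)$ therefore correspond to those of $H^k_\fraka(R_\QQ)$, and are finite in number by Lemma~\ref{lemma:rational}.

By~\S\ref{subsection:bass}, it remains to prove tameness at a prime $\frakq$ containing some $p$; let $d$ be its height. By~\eqref{equation:modp} and the previous paragraph, $p$ acts invertibly on the cone of the map $\calH^k\Ltensor_AR\to H^k_\fraka(R)$. The cone is thus killed by $E(\frakq)\Ltensor_R-$, and~\eqref{equation:duality} gives
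\[
H^j_\frakq\big(H^k_\fraka(R)_\frakq\big)\ \cong\ \Tor^A_{d-j}\big(\calH^k,E(\frakq)\big)\,.
\]
By Lemma~\ref{lemma:crystal}, this is a finite direct sum of copies of $E(\frakq)$.
\end{proof}

\end{document}
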